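\documentclass{article}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\tor}{(\C^*)^2}
\newcommand{\am}{\mathcal{A}}
\newcommand{\Ha}{\mathcal{H}}
\newcommand{\dd}{\partial}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\newtheorem{thm}{Theorem}
\newtheorem*{thmquote}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem{cor}{Corollary}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\begin{document}

\title{Linear operators preserving Harnack curves.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The real curves in $\tor$ whose amoebas have maximal area are the
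Harnack curves. Their equations are a two-variable counterpart of
polynomials with only real roots of one sign.

We characterize the linear operators which take Harnack polynomials to
Harnack polynomials, for arbitrary Newton polygons. It is enough to test an
operator on an explicit family of polynomials supported on segments and
triangles. For diagonal operators the test is finite, which gives a
P\'olya--Schur theorem in two variables. We also show that a polynomial
multiplier preserves Harnack curves at every scale if and only if it is
{\em hyperbolic}. This is Laguerre's theorem in two variables.
\end{abstract}

\section{Introduction.}
We write a real Laurent polynomial in two variables in the form
$$f(z)=\sum_{m\in\Z^2}(-1)^{m_1m_2}a_m z_1^{m_1}z_2^{m_2}$$
and call the numbers $a_m$ its {\em weights}. Let $\Delta_f$ be its Newton
polygon and $A\subset\tor$ its zero set. The amoeba $\am$ of $f$ is the image
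of $A$ under $\Log(z)=(\log|z_1|,\log|z_2|)$, see \cite{GKZ}. Passare and
Rullg{\aa}rd \cite{PaRu} proved that
\begin{equation}\label{area}
\Area(\am)\le\pi^2\Area(\Delta_f).
\end{equation}
We call $f$ {\em extremal} if $\Area(\Delta_f)>0$ and \eqref{area} is an
equality. Mikhalkin and Rullg{\aa}rd \cite{MR} showed that the extremal
polynomials are the equations of the (possibly singular) Harnack curves.

Let $E=[m,m+du]$ be a lattice segment, where $u$ is a primitive vector. We
put $f_E(y)=\sum_{k=0}^d a_{m+ku}y^k$.

\begin{defn}
A polynomial $f\neq0$ with non-negative weights is a {\em Harnack polynomial}
if it is extremal, or if $\Delta_f$ is a segment $E$ and all roots of $f_E$
are real, or if $f$ is a monomial. For a convex lattice polygon $\Delta$ we
denote by $\R^\Delta$ the space of real polynomials supported in $\Delta$,
and by $\Ha(\Delta)\subset\R^\Delta$ the set of Harnack polynomials.
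\end{defn}

The condition on the signs is only a normalization: every extremal
polynomial satisfies it after a substitution $f\mapsto\pm f(\pm z_1,\pm z_2)$,
see Lemma \ref{signs}. Segments and monomials are included because they occur
as limits. The set $\Ha(\Delta)$ is invariant under the {\em rescalings}
$a_m\mapsto\kappa e^{\la m,x\ra}a_m$, where $\kappa>0$ and $x\in\R^2$.

Harnack polynomials resemble polynomials in one variable with negative roots.
By the work of Kenyon, Okounkov and Sheffield \cite{KOS}, \cite{KO}, the
partition functions of dimer models on a torus take the place of the
elementary symmetric functions. Recent papers of Nisse \cite{Ni} and
Pylyavskyy \cite{Py} carry the analogy to Descartes' rule and to P\'olya
frequency sequences.

A central part of the one-variable theory describes the linear operators
which keep the roots real. Laguerre showed that one may multiply the $k$-th
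coefficient of a polynomial of degree $d$ by $\varphi(k)$, provided that all
roots of $\varphi$ are real and lie outside $[0,d]$, see \cite{RS}. P\'olya and
Schur \cite{PS} showed that a diagonal operator need only be tested on the
polynomials $(1+y)^d$. General operators were characterized by Borcea and
Br\"and\'en \cite{BB}. These results rest on factorization into linear factors
and on the absence of roots in a half-plane. An extremal polynomial is
irreducible, and it is not defined by a zero-free region. Nevertheless, we
show that all three results have counterparts for Harnack curves.

First we introduce the polynomials which replace $(1+y)^d$. Let $\tau$ be a
lattice triangle with vertices $v_0,v_1,v_2$ and let $n=2\Area(\tau)$. The
vectors $u_i=(v_i-v_0)/n$, $i=1,2$, generate a lattice $M$ which contains
$\Z^2$ with index $n$. The product
\begin{equation}\label{norm}
z^{v_0}\prod_{\chi:M/\Z^2\to\C^*}
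\bigl(1+\chi(u_1)z^{u_1}+\chi(u_2)z^{u_2}\bigr)
\end{equation}
over all characters $\chi$ is a Laurent polynomial with integer coefficients
and Newton polygon $\tau$. Let $N_\tau$ be the polynomial whose weights are
the absolute values of these coefficients. For example, for the triangle of
plane cubics the product is $(1+z_1+z_2)^3-27z_1z_2$.

\begin{defn}
A polynomial is {\em elementary} if it is a rescaling of some $N_\tau$, or a
Harnack polynomial whose Newton polygon is a segment $E$ such that $f_E$ has
at most two distinct roots, or a monomial with positive weight.
\end{defn}

All elementary polynomials are Harnack (Lemma \ref{triangle}). Our first main
result says that they are the only ones which have to be checked.

\begin{thm}\label{main}
Let $\Delta$ and $\Delta'$ be convex lattice polygons and let
$T:\R^\Delta\to\R^{\Delta'}$ be any linear map. The following conditions are
equivalent.
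\begin{enumerate}
\item $T$ maps $\Ha(\Delta)$ into $\Ha(\Delta')$.
\item $T$ maps every elementary polynomial supported in $\Delta$ into
$\Ha(\Delta')$.
\end{enumerate}
\end{thm}

If $b$ is a function on $\Delta\cap\Z^2$, we write $b\circ f$ for the
polynomial with the weights $b(m)a_m$, and we call $b$ a {\em multiplier}.

\begin{cor}\label{ps}
A positive multiplier $b$ preserves $\Ha(\Delta)$ if and only if the following
finitely many conditions hold.
\begin{itemize}
\item For every lattice triangle $\tau\subset\Delta$ the polynomial
$b\circ N_\tau$ is Harnack.
\item For every lattice segment $[m,m+du]\subset\Delta$, with $u$ primitive,
all roots of $\sum_k b(m+ku)\binom dk y^k$ are real.
\end{itemize}
\end{cor}

The second main result concerns polynomial multipliers, that is, differential
operators $\varphi(z_1\dd/\dd z_1,z_2\dd/\dd z_2)$. It ties the Harnack curves
to another extreme class of real curves, the hyperbolic ones, whose ovals are
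nested as deeply as the degree allows.

\begin{thm}\label{lag}
Let $\Delta$ be a convex lattice polygon of positive area, and let $\varphi$
be a real polynomial in two variables, of any degree, which is positive on
$\Delta$. The following conditions are equivalent.
\begin{enumerate}
\item $\varphi$ is hyperbolic: its restriction to every real line meeting
$\Delta$ has only real roots.
\item For every integer $k\ge1$ the multiplier $\varphi(m/k)$ preserves
$\Ha(k\Delta)$.
\end{enumerate}
\end{thm}

\begin{cor}\label{zeros}
Suppose that $\varphi$ is positive in the interior of $\Delta$ and has only
real roots on every real line meeting this interior. If $f\in\Ha(\Delta)$,
then $\varphi\circ f$ is a Harnack polynomial or zero.
\end{cor}

The simplest case of Corollary \ref{zeros}, where $\varphi$ is linear and
vanishes on a side of $\Delta$, is the Rolle principle conjectured in
\cite[Conjecture 22.1]{Ni}. It was proved there in some cases of lattice width
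two and three.

\begin{rmk}
In one variable the coefficientwise product of two polynomials with negative
roots again has negative roots (Mal\'o's theorem, see \cite{RS}). We do not
know whether the product of the weights of two Harnack polynomials with the
same Newton polygon is always Harnack. Corollary \ref{ps} reduces this
question to the case where one factor is some $N_\tau$.
\end{rmk}

\section{Harnack curves and their equations.}
Let $f$ be a real polynomial with $\Area(\Delta_f)>0$ and without multiple
factors. Let $\bar A$ be the closure of $A$ in the toric surface of
$\Delta_f$. To each side $E$ of $\Delta_f$ there corresponds an axis $l_E$ of
this surface. The points of $\bar A\cap l_E$ are given, up to sign, by the
roots of the {\em side polynomial} $f_E$. Its degree is the integer length
$d_E$ of $E$. Let $\gamma$ be the number of interior lattice points of
$\Delta_f$. By a {\em node} we always mean an ordinary real isolated double
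point of $A$.

\begin{defn}[cf. \cite{Mi}, \cite{MR}, \cite{KO}, \cite{Ol}]
The curve $\bar A$ is a {\em Harnack curve} if the following holds.
\begin{itemize}
\item $\bar A$ has no singular points except nodes.
\item The real part of $\bar A$ has $\gamma+1$ components, nodes included.
\item One component contains disjoint arcs, one for each side $E$ and in the
cyclic order of the sides, such that the arc of $E$ contains all of
$\bar A\cap l_E$.
\end{itemize}
\end{defn}
As in \cite{KO} and \cite{Ol}, the curve is allowed to be tangent to the axes.
We use the main theorem of \cite{MR} in the following form.

\begin{thmquote}[Mikhalkin, Rullg{\aa}rd \cite{MR}]
A real polynomial $f$ with $\Area(\Delta_f)>0$ is extremal if and only if it
is irreducible and $\bar A$ is a Harnack curve. In this case $\Log|_A$ is at
most 2-1, and it identifies $\am$ with the quotient of the normalization of
$A$ by complex conjugation. In particular $\am$ is a connected surface with
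boundary, and $\dd\am$ is the one-to-one image of the non-singular real points
of $A$.
\end{thmquote}

We call an extremal polynomial {\em strict} if it has no nodes and its side
polynomials have simple roots. A Harnack polynomial whose Newton polygon is a
segment $E$ is strict if $f_E$ has simple roots. Monomials are strict.

Fix a positive definite quadratic form $q$ on $\R^2$ whose three coefficients
are linearly independent over $\Q$, and put
$$f_t=e^{-tq}\circ f.$$
The form $q$ induces a primitive triangulation of every lattice polygon, and
$(-1)^{m_1m_2}$ is the Harnack distribution of signs. Hence patchworking gives
the following statement. (For segments it is elementary.)

\begin{thmquote}[Viro's patchworking, \cite{IV}, {\cite[Corollary A4]{Mi}}]
If the weights of $f$ are positive at all lattice points of $\Delta_f$, then
$f_t$ is a strict Harnack polynomial for all sufficiently large $t$.
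\end{thmquote}

For a parity class $c\in(\Z/2)^2$ and $x\in\R^2$ put
$$F_c(x)=\sum_{m\equiv c}a_me^{\la m,x\ra}-\sum_{m\not\equiv c}a_me^{\la m,x\ra}.$$
We call these the {\em parity functions} of $f$. They are the restrictions of
$f$ to the four real quadrants: $F_{(0,0)}(x)=f(-e^{x_1},-e^{x_2})$, and the
other three are the values of $-f$ at the other three points
$(\pm e^{x_1},\pm e^{x_2})$. For a polynomial $\varphi$ the parity functions of
$\varphi\circ f$ are $\varphi(\dd)F_c$, where $\dd=(\dd/\dd x_1,\dd/\dd x_2)$.

We say that $f$ is {\em singular at} $(c,x)$ if $F_c$ and its gradient vanish
at $x$. A strict polynomial is nowhere singular. An extremal polynomial is
singular exactly at its nodes, and there the Hessian of $F_c$ is definite.

\begin{lem}\label{pert}
Let $f$ be extremal and let $g\in\R^{\Delta_f}$ be small. Then $f+g$ is
extremal if and only if its side polynomials have only real roots and it has a
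real zero near each node of $f$. In particular, strictness is an open
condition in $\R^{\Delta_f}$.
\end{lem}
\begin{proof}
Away from the nodes the curve $\bar A$ is non-singular, so it moves by a small
isotopy. Its real points on the axes stay in the same arcs. Near a node the
function $F_c$ keeps a single non-degenerate extremum. So the node persists,
becomes an oval, or leaves no real points. The lemma now follows from the
definition of a Harnack curve.
\end{proof}

\begin{lem}\label{closed}
Let $f\ne0$ be a limit of extremal polynomials $f^k\in\R^\Delta$. If
$\Area(\Delta_f)>0$, then $f$ is extremal. If $\Delta_f$ is a segment $E$, then
$f_E$ has only real roots. Consequently $\Ha(\Delta)\cup\{0\}$ is closed.
\end{lem}
\begin{proof}
Let $\mu$ be the Monge-Amp\`ere measure of the Ronkin function of $f$, and let
$\lambda$ be Lebesgue measure. By \cite{PaRu}, $\mu$ is supported in $\am$, has
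mass $\Area(\Delta_f)$, and is at least $\lambda/\pi^2$ on $\am$. The same holds
for the measures $\mu_k$ of $f^k$, so extremality gives $\mu_k\le\lambda/\pi^2$.
The Ronkin functions are convex and converge in $L^1_{\rm loc}$, hence locally
uniformly. Thus $\mu_k\to\mu$ weakly and $\mu\le\lambda/\pi^2$. This gives
equality in \eqref{area}.

If $\Delta_f$ is a segment, then after a monomial change of coordinates $f$ is
a monomial times a real polynomial in $z_1$. Suppose this polynomial has a root
in the upper half-plane, and let $B$ be a small disk around it. For large $k$
and generic $\rho\in[1,2]$ the set $\{f^k=0,\ z_1\in B,\ |z_2|=\rho\}$ is a
non-empty union of circles. On a circle $|z_1|$ takes some value twice. These
two points and their conjugates are four points in one fiber of $\Log$, which
is impossible.

Limits of Harnack polynomials supported on segments are covered by Hurwitz's
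theorem.
\end{proof}

\begin{lem}\label{heat}
If $f$ is extremal, then $f_t$ is extremal and strict for every $t>0$. If $f$
is a Harnack polynomial, then $f_t$ is a strict Harnack polynomial for every
$t>0$.
\end{lem}
\begin{proof}
In one variable it is classical that the multiplier $e^{-sk^2}$, $s>0$, keeps
the roots real \cite{RS}. It also makes the non-zero roots simple. Indeed, in
the coordinate $x=\log|y|$ it acts as $e^{-s\dd^2}$. A root of order $j\ge2$ at
time $s$ would split, at a slightly earlier time, like the roots of
$e^{\dd^2}x^j$, and these are not all real. This settles the case of segments,
and applies to the side polynomials.

Let $f$ be extremal. The set of $t\ge0$ for which $f_t$ is extremal is closed
by Lemma \ref{closed}. Take $t$ in this set and a node of $f_t$. The
$t$-derivative of the corresponding critical value of $F_c$ is $-q(\dd)F_c$.
Its sign is opposite to that of the Hessian. So the node becomes an oval when
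$t$ increases, and leaves no real points when $t$ decreases. By Lemma
\ref{pert} the first fact shows that $f_t$ is extremal for all $t\ge0$. The
second fact then shows that there are no nodes for $t>0$.
\end{proof}

The description of the amoeba by four signs in the next lemma is familiar from
\cite{KO}. The statement on the weights is deduced in \cite{Ni}, for
non-singular curves, from the theory of dimers. We give a direct proof.

\begin{lem}\label{signs}
Every extremal polynomial becomes a Harnack polynomial after a substitution
$f\mapsto\pm f(\pm z_1,\pm z_2)$. If $f$ is a Harnack polynomial, then its
weights are positive at all lattice points of $\Delta_f$, and $F_c\le0$ on
$\am$ for every $c$. In particular, the Hessian of $F_c$ at a node is negative
definite.
\end{lem}
\begin{proof}
Let $f$ be extremal and consider the signs of the four numbers
$f(\pm e^{x_1},\pm e^{x_2})$. They are constant on the interior of $\am$ with
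the nodes removed, and exactly one of them changes when $x$ crosses $\dd\am$.
Where a vertex monomial dominates, their product is positive. So inside $\am$
one sign differs from the other three. The eight substitutions act simply
transitively on the eight such patterns. Hence exactly one substitution makes
all four $F_c$ negative inside $\am$. Call the resulting polynomial normalized.
At each point outside its amoeba exactly one $F_c$ is positive.

An extremal polynomial is normalized if and only if all four $F_c$ are negative
at some point. This is an open condition. Therefore the normalizing
substitution is constant in continuous families of extremal polynomials.

Let $f$ be normalized. Then so is $f_t$. If $a_m\neq0$ and $t$ is large, the
term of $f_t$ with exponent $m$ dominates at $x=t\nabla q(m)$. If $a_m$ were
negative, three parity functions would be positive there. So normalized
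polynomials have non-negative weights. This applies to all small perturbations
of the strict polynomial $f_1$. Hence the weights of $f_1$, and so those of
$f$, are positive on $\Delta_f\cap\Z^2$. A non-trivial substitution changes the
sign of one of these weights, since $\Delta_f$ contains a primitive triangle.
Thus the extremal Harnack polynomials are exactly the normalized ones. Nodes
lie over the interior of $\am$, which gives the sign of the Hessian.

If $\Delta_f=E=[m,m+du]$, then the roots of $f_E$ are negative, so its
coefficients are positive. The amoeba is given by $f_E(-e^{\la u,x\ra})=0$. Two
parity functions vanish on it and the other two are negative everywhere.
\end{proof}

\begin{lem}\label{quasi}
For every $\Delta$ there is a constant $C$ with the following property. If
$m$ and $v_i$ are lattice points of $\Delta$ and $m=\sum\theta_iv_i$, where
$\theta_i>0$ and $\sum\theta_i=1$, then the weights of every
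$f\in\Ha(\Delta)$ satisfy
\begin{equation}\label{conc}
\prod_i a_{v_i}^{\theta_i}\le Ca_m.
\end{equation}
\end{lem}
\begin{proof}
We may assume that $m\in\Delta_f$. The inequality is invariant under
rescalings. Take an affine function which supports the least concave majorant
of $\log a$ at $m$, and rescale so that it becomes zero. Now all weights are at
most 1, and $m$ lies in the convex hull of the points of weight 1. The Harnack
polynomials with these two properties form a compact set by Lemma
\ref{closed}. On this set $a_m>0$ by Lemma \ref{signs}.
\end{proof}

\section{Linear families of Harnack polynomials.}
The set $\Ha(\Delta)$ is not convex in general, but through most of its points
there pass many straight segments. In this section we use them to move a
Harnack polynomial to an elementary one while keeping a few linear conditions.
In one variable a similar device underlies the degree principle for symmetric
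polynomials, see \cite{Ri}. We write $\sigma(f)$ for the sum of the weights of
$f$. The set $\Ha(\Delta)\cap\{\sigma=1\}$ is compact.

\begin{lem}\label{triangle}
The polynomial $N_\tau$ is Harnack. Suppose that $f$ is a Harnack polynomial
with $\Delta_f=\tau$, that $f$ has $\gamma$ nodes, and that each side
polynomial has only one distinct root. Then $f$ is a rescaling of $N_\tau$.
\end{lem}
\begin{proof}
The amoeba of \eqref{norm} is the preimage of the amoeba of a line under the
map $x\mapsto(\la u_1,x\ra,\la u_2,x\ra)$, whose determinant is $\pm1/n$. Its
area is $n\pi^2/2=\pi^2\Area(\tau)$. So \eqref{norm} is extremal, and $N_\tau$
is Harnack by Lemma \ref{signs}.

The curve of $f$ is rational, and it has one branch at each of the three axes.
On the branch at $l_E$ the function $z^m$ has order $d_E\la n_E,m\ra$, where
$n_E$ is the primitive inner normal to $E$. These orders determine a map from
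a sphere with three punctures to $\tor$, up to a translation of $\tor$. The
parametrization of the curve \eqref{norm} by the line $1+z^{u_1}+z^{u_2}=0$ has
the same orders. So the two curves are translates of each other. Since $f$ is
irreducible and the Newton polygons agree, the coefficients of $f$ differ from
those of \eqref{norm} by factors $\kappa\beta^m$, with $\kappa\in\C^*$ and
$\beta\in\tor$. It remains to take absolute values.
\end{proof}

\begin{lem}\label{lin}
For every Harnack polynomial $f$ there is a linear subspace
$L_f\subset\R^{\Delta_f}$ such that $f+g$ is Harnack for all small $g\in L_f$,
and such that
\begin{itemize}
\item $\dim L_f\ge3$ if $\Area(\Delta_f)>0$;
\item $\dim L_f\ge4$ if $f$ is not elementary.
\end{itemize}
\end{lem}
\begin{proof}
Let $\Area(\Delta_f)>0$. Define $L_f$ as the space of those $g$ which vanish at
the nodes of $f$ and for which $g_E$ is divisible by $\gcd(f_E,f_E')$ for every
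side $E$. The quotient of $f_E$ by this divisor has simple real roots, so
$(f+g)_E$ has real roots when $g\in L_f$ is small. By Lemmas \ref{pert} and
\ref{signs}, $f+g$ is Harnack.

Suppose that $f$ has $\nu$ nodes and that $f_E$ has $r_E$ distinct roots. We
have imposed $\nu+\sum(d_E-r_E)$ conditions on a space of dimension
$\gamma+\sum d_E$. Therefore
$$\dim L_f\ge(\gamma-\nu)+\sum_E r_E\ge3.$$
If $\dim L_f=3$, then $\Delta_f$ is a triangle, $\nu=\gamma$ and all $r_E=1$. In
this case $f$ is elementary by Lemma \ref{triangle}.

If $\Delta_f$ is a segment $E$, the same divisibility condition defines a space
of dimension $r_E+1$. For a monomial we take $L_f=\R f$.
\end{proof}

\begin{cor}\label{coin}
Let $f\in\Ha(\Delta)$. Let $\lambda_1,\lambda_2,\lambda_3$ be linear
functionals on $\R^\Delta$ which do not all vanish at $f$, and let $\lambda_0$
be a linear combination of all the weights with positive coefficients. Then
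there is an elementary $e\in\Ha(\Delta)$ with
$$\lambda_i(e)=\lambda_i(f)\quad(i=1,2,3),\qquad \lambda_0(e)\le\lambda_0(f).$$
\end{cor}
\begin{proof}
Among the elements of $\Ha(\Delta)$ satisfying the three equations, those which
minimize $\lambda_0$ form a non-empty compact set. Let $e$ be a point of this
set with the greatest Euclidean norm. If $e$ is not elementary, there is a small
$g\in L_e$, $g\ne0$, annihilated by $\lambda_1,\lambda_2,\lambda_3$. By
minimality $\lambda_0(g)=0$. Then $e+g$ and $e-g$ are both minimizers, and one
of them has a greater norm than $e$.
\end{proof}

The same device gives an analogue of Laguerre's inequality $pp''\le p'^2$. It
is needed for Theorem \ref{lag}.

\begin{lem}\label{concave}
Let $f$ be a strict Harnack polynomial with $\Area(\Delta_f)>0$. Then the
Hessian of $\log F_c$ is negative definite wherever $F_c>0$.
\end{lem}
\begin{proof}
After a rescaling we may work at $x=0$. Fix $c$, a non-zero vector $n\in\R^2$
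and a number $\beta$. For a polynomial $g$ with parity functions $G_c$ put
$$\Phi_g(s)=e^{-\beta s}G_c(sn).$$
We first show that no Harnack polynomial $g$ satisfies
\begin{equation}\label{bad}
\Phi_g(0)>0,\qquad\Phi_g'(0)=0,\qquad\Phi_g''(0)>0.
\end{equation}
Otherwise, for some $\Delta$ and some $\eta>0$, the set
$$S=\{g\in\Ha(\Delta):\ \sigma(g)=1,\ \Phi_g(0)>0,\ \Phi_g'(0)=0,\
\Phi_g''(0)\ge\eta\}$$
is not empty.

We claim that $S$ is compact. There is $\delta>0$ such that
$\Phi_g''\ge\eta/2$ on $[-\delta,\delta]$ for all $g\in S$. So $\Phi_g>0$ on this
interval, and by Lemma \ref{signs} the points $\pm\delta n$ lie in one component
of the complement of the amoeba of $g$. Let $h$ be a limit of elements of $S$.
It is a Harnack polynomial with $\Phi_h(\pm\delta)>0$, so $\pm\delta n$ lie
outside its amoeba. Recall from \cite{FPT} that the components of the
complement are convex and are distinguished by their orders, that is, by the
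winding numbers of the polynomial on the fibers of $\Log$. Winding numbers are
stable under small perturbations. Hence $\pm\delta n$ lie in the same component
for $h$, and this component contains $0$. Thus $\Phi_h(0)\ne0$ and $h\in S$.

Among the points of $S$ which maximize $\Phi_g''(0)$, choose $g$ with the
greatest Euclidean norm. If $\Area(\Delta_g)>0$, Lemma \ref{lin} gives a small
$h\in L_g$, $h\ne0$, with $\sigma(h)=\Phi_h'(0)=0$. By maximality
$\Phi_h''(0)=0$. Then $g\pm h$ are both maximizers, contrary to the choice of
$g$. So $\Delta_g$ is a segment or a point, and
$G_c(x)=\kappa e^{\la m,x\ra}\prod(e^{\la u,x\ra}-r_i)$ with all $r_i>0$. But then
$\log G_c$ is concave near $0$, which contradicts \eqref{bad}.

Now let $f$ be as in the lemma, with $F_c(0)>0$. Choose $\beta$ so that
$\Phi_f'(0)=0$. We have shown that $\Phi_f''(0)\le0$, and it remains to exclude
equality. All polynomials of $\R^{\Delta_f}$ close to $f$ are Harnack. So in the
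case of equality the functional $g\mapsto\Phi_g''(0)$ vanishes on the kernel of
$g\mapsto\Phi_g'(0)$. Put $\ell(m)=\la n,m\ra-\beta$. We obtain
$\ell^2=\kappa\ell$ on $\Delta_f\cap\Z^2$ for a constant $\kappa$. Hence all
lattice points of $\Delta_f$ lie on the two lines $\ell=0$ and $\ell=\kappa$,
and $\kappa\neq0$. Since $\Phi_f'(0)=0$, the second line contributes zero to
$F_c(0)$, so it contains a point of $\Delta_f$ of class $c$. Since $F_c(0)>0$,
the first line also contains such a point. The midpoint of these two points is
a lattice point of $\Delta_f$ with $\ell=\kappa/2$, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}.}
The implication $1\implies2$ holds because elementary polynomials are Harnack.
Assume condition 2. Monomials are elementary, so in terms of the weights the
matrix of $T$ is non-negative and has no zero column. Hence for
$f\in\Ha(\Delta)$ the polynomial $Tf$ is non-zero and has non-negative weights.
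We shall see that $(Tf)_t$ is Harnack for large $t$, and that it does not
degenerate while $t$ decreases to $0$.

\subsection{Large values of $t$.}
\begin{lem}\label{Tconc}
For every $f\in\Ha(\Delta)$ the weights of $Tf$ satisfy \eqref{conc}, with the
constant $C$ of the polygon $\Delta'$. In particular, they are positive at all
lattice points of $\Delta_{Tf}$.
\end{lem}
\begin{proof}
Write $[h]_m$ for the weights of a polynomial $h$. We may assume that the left
side of \eqref{conc} is not zero. Its logarithm is linear in $\theta$, so it is
enough to treat at most three points $v_i$. Apply Corollary \ref{coin} with
$\lambda_i(g)=[Tg]_{v_i}$ and $\lambda_0(g)=[Tg]_m+\delta\sigma(g)$, where
$\delta>0$. Since $Te$ is Harnack, we get
$$\prod_i[Tf]_{v_i}^{\theta_i}=\prod_i[Te]_{v_i}^{\theta_i}\le C[Te]_m
\le C\bigl([Tf]_m+\delta\sigma(f)\bigr).$$
Now let $\delta\to0$.
\end{proof}

\begin{lem}\label{large}
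There is $t_0$ such that $(Tf)_t$ is nowhere singular for all $t\ge t_0$ and all
$f\in\Ha(\Delta)$.
\end{lem}
\begin{proof}
Otherwise there is a sequence of singular polynomials $(Tf^k)_{t_k}$ with
$t_k\to\infty$. Rescale them to polynomials $h^k$ which have $\sigma(h^k)=1$ and
are singular at $x=0$. A subsequence converges to a polynomial $h$ which is
singular at some $(c,0)$.

Suppose that a lattice point $m$ of $\Delta_h$ is not a vertex. Write
$m=\sum\theta_iv_i$, where the $v_i$ are vertices of $\Delta_h$. Then
$\epsilon=\sum\theta_iq(v_i)-q(m)>0$, and Lemma \ref{Tconc} gives
$$C[h^k]_m\ge e^{t_k\epsilon}\prod_i[h^k]_{v_i}^{\theta_i}\longrightarrow\infty.$$
This is impossible. So all lattice points of $\Delta_h$ are vertices, and
therefore no two of them have the same parity. Since $h$ is singular at
$(c,0)$, one vertex has class $c$, and this vertex is a convex combination of
the others. This is a contradiction.
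\end{proof}

\subsection{Absence of degenerations.}
\begin{lem}\label{nonode}
For all $t>0$ and all $f\in\Ha(\Delta)$ the polynomial $(Tf)_t$ is nowhere
singular.
\end{lem}
\begin{proof}
Fix $(c,x)$. Let $J_t:\R^\Delta\to\R^3$ be the linear map which sends $f$ to the
value and the gradient at $x$ of the parity function of class $c$ of $(Tf)_t$.
Suppose that the compact set
$$S_t=\{f\in\Ha(\Delta):\ \sigma(f)=1,\ J_tf=0\}$$
is non-empty for some $t>0$. By Lemma \ref{large} and compactness there is a
greatest such $t$. For this $t$ let $f$ be a point of $S_t$ with the greatest
Euclidean norm.

Suppose that $J_t$ maps $L_f$ onto $\R^3$. Then for $t'$ slightly greater than
$t$ the equation $J_{t'}(f+g)=0$ has a small solution $g\in L_f$. So $S_{t'}$ is
not empty, contrary to the choice of $t$. Thus $J_t$ has rank at most 2 on
$L_f$.

If $\dim L_f\ge4$, there is a small $g\in L_f$, $g\neq0$, with $J_tg=0$ and
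$\sigma(g)=0$. Then $f\pm g\in S_t$, contrary to the choice of $f$. So $f$ is
elementary by Lemma \ref{lin}. Hence $Tf$ is Harnack, and $(Tf)_t$ is strict by
Lemma \ref{heat}. This contradicts $J_tf=0$.
\end{proof}

\begin{lem}\label{noroot}
Let $t>0$ and $f\in\Ha(\Delta)$. Let $E$ be a side of $\Delta_{Tf}$, or
$\Delta_{Tf}$ itself if it is a segment. Then the polynomial $((Tf)_t)_E$ has no
multiple real root.
\end{lem}
\begin{proof}
The matrix of $T$ is non-negative and the weights of $f$ are positive on
$\Delta_f$. Hence $T$ maps $\R^{\Delta_f}$ into $\R^{\Delta_{Tf}}$. For
$g\in\R^{\Delta_f}$ put $p_g=((Tg)_t)_E$. Suppose that $p_f$ has a multiple real
root $\rho$, necessarily negative. Apply Corollary \ref{coin} in $\Ha(\Delta_f)$
to the functionals $p_g(\rho)$, $p_g'(\rho)$, $p_g(1)$, with $\lambda_0=\sigma$.
We get an elementary $e$ such that $p_e\ne0$ and $\rho$ is a multiple root of
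$p_e$. But $(Te)_t$ is strict by Lemma \ref{heat}, and $E$ meets its Newton
polygon in a face. So all non-zero roots of $p_e$ are simple.
\end{proof}

Now let $f\in\Ha(\Delta)$ and $h=Tf$. By Lemma \ref{Tconc} and patchworking,
$h_t$ is a strict Harnack polynomial for large $t$. The set of $t>0$ for which
$h_t$ is Harnack is closed in $(0,\infty)$ by Lemma \ref{closed}. For $t$ in
this set $h_t$ is strict by Lemmas \ref{nonode} and \ref{noroot}, so the set is
also open. Thus $h_t$ is Harnack for all $t>0$, and $h$ is Harnack by Lemma
\ref{closed}. This proves Theorem \ref{main}.

\subsection{Proof of Corollary \ref{ps}.}
The conditions are clearly necessary. Suppose they hold. A multiplier commutes
with rescalings, so the first condition covers all elementary polynomials of
triangles. By the Schur--Szeg\H{o} composition theorem \cite{RS}, if
$\sum b_k\binom dk y^k$ has only negative roots and $\sum_{k\le d}a_ky^k$ has
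only real roots, then $\sum b_ka_ky^k$ has only real roots. So the second
condition covers all Harnack polynomials of segments. Theorem \ref{main} now
applies.

\section{Proof of Theorem \ref{lag}.}
\subsection{Implication $1\implies2$.}
We use the solution of the Lax conjecture.

\begin{thmquote}[Helton, Vinnikov \cite{HV}]
Let $\varphi$ be a real polynomial in two variables with $\varphi(0)=1$, which
has only real roots on every real line through $0$. Then
$\varphi(w)=\det(I+w_1M_1+w_2M_2)$ for some real symmetric matrices $M_1,M_2$.
\end{thmquote}

By a {\em pencil} of size $N$ we mean an affine map from $\R^2$ to the real
symmetric $N\times N$ matrices. Under condition 1, $\varphi$ is a positive
multiple of the determinant of a pencil which is positive definite at one point
of $\Delta$. Since $\varphi>0$ on $\Delta$, the pencil is positive definite on all
of $\Delta$. Condition 1 passes from $(\varphi,\Delta)$ to
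$(\varphi(\cdot/k),k\Delta)$, so we may take $k=1$. By Lemmas \ref{heat} and
\ref{closed} we need only consider strict polynomials. Thus it is enough to
prove the following lemma.

\begin{lem}\label{pencil}
Let $f$ be a strict Harnack polynomial and let $M$ be a pencil which is positive
definite on $\Delta_f$. Then $(\det M)\circ f$ is a strict Harnack polynomial.
\end{lem}

We first record a fact from linear algebra.

\begin{lem}\label{alg}
Let $M_1,M_2$ and $Q_{11},\ Q_{12}=Q_{21},\ Q_{22}$ be real symmetric matrices of
size $N\ge1$. Suppose that $Q(n)=\sum n_in_jQ_{ij}$ is positive definite for all
non-zero $n\in\R^2$, and that
$$Q_{1j}M_1+Q_{2j}M_2=0,\qquad j=1,2.$$
Then $M_1$ and $M_2$ have a common non-zero null vector.
\end{lem}
\begin{proof}
If $M_1$ is invertible, then $M_2M_1^{-1}=-Q_{22}^{-1}Q_{12}$. This matrix has
real eigenvalues, because $Q_{22}$ is positive definite. So in every case some
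non-trivial real combination of $M_1$ and $M_2$ has a null vector $\eta\neq0$.
This means that $M_i\eta=n_i\xi$ for a vector $\xi$ and a non-zero $n\in\R^2$.
Then $Q(n)\xi=\sum_j n_j\sum_iQ_{ij}M_i\eta=0$, so $\xi=0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{pencil}]
On a lattice segment $E\subset\Delta_f$ the function $\det M$ is a product of real
linear factors which are positive on $E$. Such a factor acts on a polynomial $p$
in one variable as $p\mapsto\alpha p+\beta yp'$. If the roots of $p$ are simple
and negative and $\beta\ne0$, the result alternates in sign at these roots, so
its roots are again simple and real. They are negative because its coefficients
are positive. This proves the lemma when $\Delta_f$ is a segment. It also shows
that the side polynomials always keep simple real roots.

Let $\Area(\Delta_f)>0$. We use induction on the size $N$, the case $N=0$ being
trivial. Choose a point $o$ in the interior of $\Delta_f$ and write pencils in
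the coordinate $w=m-o$. We multiply all parity functions by $e^{-\la o,x\ra}$, so
that a polynomial in $w$ still acts on them by the substitution $w=\dd$. This
factor affects neither their signs, nor their singular zeros, nor the Hessians
of their logarithms. By a congruence we may assume that
$M(w)=I+w_1M_1+w_2M_2$.

\smallskip
{\em A minimal counterexample.}
Let $K$ be the set of pairs $(M_1,M_2)$ for which $M$ is positive semidefinite on
$\Delta_f-o$. It is compact and convex, with $0$ in its interior. The pairs
allowed in the lemma are those in $sK$ with $s<1$. Suppose that the lemma fails
for some pair. Strictness is an open condition and the pair $0$ gives $f$. So
there is a least $s\in(0,1)$ such that the lemma fails for a pair in $sK$. Let $M$
be the corresponding pencil.

By Lemma \ref{closed}, every pair in $sK$ produces a Harnack polynomial with
Newton polygon $\Delta_f$. The side polynomials of $(\det M)\circ f$ have simple
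roots, so this polynomial has a node, say at $(c,p)$. Put
$$G=(\det M)(\dd)F_c,\qquad U=(\adj M)(\dd)F_c,$$
where $\adj$ denotes the adjugate matrix. Then $U$ is a function on $\R^2$ with
values in symmetric matrices, and
\begin{equation}\label{dirac}
U+M_1\dd_1U+M_2\dd_2U=G\cdot I.
\end{equation}
By Lemma \ref{signs}, $G$ has a non-degenerate local maximum at $p$, and $G(p)=0$.

\smallskip
{\em The first variation.}
Let $W$ be the set of vertices of the polygon $s^{-1}(\Delta_f-o)$. Let
$B(w)=B_0+w_1B_1+w_2B_2$ be a pencil which is positive semidefinite on $W$. For
$\epsilon>0$ the pencil $M+\epsilon B$ is congruent to the pencil of a pair in
$sK$. So it produces a Harnack polynomial, and by Lemma \ref{pert} the local
maximum near $p$ stays non-negative. The derivative of this maximum at
$\epsilon=0$ is
$$\Lambda(B)=\tr\bigl(B_0U+B_1\dd_1U+B_2\dd_2U\bigr)(p).$$
Hence $\Lambda(B)\ge0$ for all such $B$. The constant pencil $I$ is positive
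definite on $W$. By convex duality there are therefore positive semidefinite
matrices $P_w$, $w\in W$, such that $\Lambda(B)=\sum_w\tr(B(w)P_w)$ for all
pencils $B$. In other words,
\begin{equation}\label{moments}
U(p)=\sum_wP_w,\qquad\dd_iU(p)=\sum_ww_iP_w.
\end{equation}
Moreover $\Lambda(M)=N\,G(p)=0$. All matrices $M(w)$ and $P_w$ are positive
semidefinite, so
\begin{equation}\label{slack}
M(w)P_w=0\qquad(w\in W).
\end{equation}

\smallskip
{\em The second derivatives.}
Differentiate \eqref{dirac} at $p$, where the gradient of $G$ vanishes. Also
multiply \eqref{slack} by $w_j$ and sum over $W$, using \eqref{moments}. We obtain
$$\dd_jU(p)+\sum_iM_i\,\dd_i\dd_jU(p)=0,\qquad
\dd_jU(p)+\sum_iM_i\sum_ww_iw_jP_w=0.$$
Put
$$Q_{ij}=\sum_ww_iw_jP_w-\dd_i\dd_jU(p).$$
Subtracting and transposing, we get $Q_{1j}M_1+Q_{2j}M_2=0$ for $j=1,2$.

We claim that $Q(n)$ is positive definite for $n\ne0$. Let $\xi\in\R^N$ be a unit
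vector, and put $H=\la U\xi,\xi\ra$ and $\pi_w=\la P_w\xi,\xi\ra\ge0$. The
polynomial $\la(\adj M)\xi,\xi\ra$ is the determinant of the compression of $M$ to
$\xi^\perp$. This compression is a pencil of size $N-1$, positive definite on
$\Delta_f-o$. By induction, $H$ is a parity function of a strict Harnack
polynomial. By \eqref{moments},
$$H(p)=\sum_w\pi_w,\qquad\dd_nH(p)=\sum_w\pi_w\la n,w\ra,$$
where $\dd_n$ is the derivative in the direction $n$. If all $\pi_w$ were zero,
this strict polynomial would be singular at $(c,p)$. So $H(p)>0$. Lemma
\ref{concave} and the Cauchy--Schwarz inequality now give
$$\dd_n^2H(p)<\frac{(\dd_nH(p))^2}{H(p)}\le\sum_w\pi_w\la n,w\ra^2.$$
This says that $\la Q(n)\xi,\xi\ra>0$, as claimed.

By Lemma \ref{alg} the matrices $M_1$ and $M_2$ have a common null vector. So
$\det M$ is the determinant of a pencil of size $N-1$ which is positive definite
on $\Delta_f-o$. By induction $(\det M)\circ f$ is strict, contrary to the choice
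of $M$.
\end{proof}

Corollary \ref{zeros} follows. Take $o$ in the interior of $\Delta$, apply the
implication just proved to $\varphi(o+(1-\delta)(m-o))$, and let $\delta\to0$,
using Lemma \ref{closed}.

\subsection{Implication $2\implies1$.}
Let $v\ne v'$ be rational points of $\Delta$ and put
$\psi(y)=\varphi(v+y(v'-v))$. Choose $k$ so that $kv$ and $kv'$ are lattice points,
and let $d$ be the integer length of the segment joining them. The weights
$\binom dj$ on this segment define an element of $\Ha(k\Delta)$. By condition 2 the
polynomial $\sum_j\psi(j/d)\binom dj y^j$ has only real roots. Hence so does the
Bernstein polynomial
$$\sum_{j=0}^d\psi(j/d)\binom dj y^j(1-y)^{d-j}.$$
Its degree is at most $\deg\psi$, and it converges to $\psi$ as $k\to\infty$. So
$\psi$ has only real roots. Every real line meeting $\Delta$ is a limit of lines
through two rational points of $\Delta$, and $\varphi$ does not vanish identically
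on it. Hurwitz's theorem gives condition 1.

\end{document}
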